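\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fl}{\mathfrak{l}}
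\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ov}{\overline}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}

\title[Skein Algebras and Generic Mapping Classes]{Skein Algebras at Roots of Unity and Generic Mapping Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves the conjecture of Andersen, Masbaum and Ueno, at prime levels, for almost all mapping classes of a closed surface of genus at least two. We give one Zariski open condition on the action of a mapping class on a finite dimensional quotient of the Kauffman bracket skein algebra. A mapping class satisfying it has infinite order in the quantum representations at roots of unity of order $2p$ and $4p$, for all but finitely many primes $p$. A random mapping class satisfies the condition with probability tending to one. The proof treats the skein algebra at such a root of unity as a $p$-adic deformation of the ring of $SL_2(\bC)$-characters.
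\end{abstract}
\maketitle

{\bf MSC2020 Classification}: 57K31, 57K20, 57K16

\section{Introduction}

The Kauffman bracket skein algebra of an oriented surface $F$ is built from framed links in $F\times[0,1]$ and depends on a nonzero complex number $\zeta$. At fourth roots of unity it is a classical object. At $\zeta=-1$ it is the ring of $SL_2(\bC)$-characters of $\pi_1(F)$ \cite{Bu,PS}, and at $\zeta=\pm{\bf i}$ it is a twisted form of that ring \cite{Ma}. Frohman, Kania-Bartoszynska and L\^{e} \cite{FKL} carried the second description over to the even part of the skein module of a three-manifold without $2$-torsion in its homology; see also \cite{X}.

At other roots of unity the skein algebra gives rise to the finite dimensional projective representations $\rho_\zeta$ of the mapping class group $\Mod(F)$ discovered by Witten, Reshetikhin and Turaev \cite{BHMV}. A basic problem is to decide how much of the geometry carried by the character variety can be seen at these roots of unity. Every Dehn twist has finite order in $\rho_\zeta$. Andersen, Masbaum and Ueno \cite{AMU} conjectured that a pseudo-Anosov mapping class has infinite order in $\rho_\zeta$ as soon as the order of $\zeta$ is large enough.

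The conjecture has been verified for special families of mapping classes. We prove it for generic ones when $\zeta$ has order $2p$ or $4p$ with $p$ prime. These are the $SO(3)$ and $SU(2)$ theories at prime level. In Section \ref{tsuji} we let $\Mod(F)$ act on the homology of $F$ and on a subquotient of finite rank of the skein algebra. The Zariski closure of the image is a connected algebraic group $\cG$, which does not depend on $p$.

\medskip
{\bf Theorem \ref{main}} {\em Let $F$ be a closed oriented surface of genus at least two. There is a nonempty Zariski open subset $\cU$ of $\cG$ with the following property. If the image of $\varphi\in\Mod(F)$ lies in $\cU$, then for all but finitely many primes $p$, and every root of unity $\zeta$ of order $2p$ or $4p$, the element $\rho_\zeta(\varphi)$ has infinite order.}
\medskip

{\bf Corollary \ref{random}} says that a random word of length $n$ in any finite symmetric generating set of $\Mod(F)$ satisfies this conclusion with probability tending to $1$ as $n\to\infty$. Such a word is also pseudo-Anosov with probability tending to $1$ \cite{Mah}. The full conjecture is not proved here. We say nothing about other levels, and the complement of $\cU$ may contain pseudo-Anosov classes.

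The starting point is that a root of unity $\zeta$ of order $2p$ is $p$-adically close to $-1$. Put $h=1+\zeta$ and $\hbar=\log(1-h)$, the latter understood as a truncated power series in $h$. For generic $\varphi$, a power of $\varphi$ with exponent prime to $p$ acts on the skein algebra, modulo $h^3$, as conjugation by $\exp(\hbar Z)$. Up to a scalar factor the skein $Z$ does not depend on $p$. If $\rho_\zeta(\varphi)$ has finite order, {\bf Proposition \ref{finite}} shows that
\be Z^p-Z \quad\text{is central modulo } h^2. \ee
This forces differences of eigenvalues of $Z$ to lie in $\mathbb{F}_p$, so that they have no term linear in $h$. Two eigenvalues can be read from the skein module of a handlebody, independently of $p$. By {\bf Proposition \ref{nonzero}} their difference generically has a nonzero linear term.

The conjecture was proved for the four-holed sphere in \cite{AMU} and for the one-holed torus by Santharoubane \cite{Sa}. Egsgaard and J{\o}rgensen \cite{EJ} treated families on punctured spheres, and March\'{e} and Santharoubane \cite{MS} treated families of point pushing maps. Detcherry and Kalfagianni \cite{DK} showed that the conjecture follows from exponential growth of the Turaev--Viro invariants of the mapping torus, which gave further families in higher genus \cite{DK,BDKY}. For one fixed prime, the density theorem of Larsen and Wang \cite{LW} implies that most mapping classes have infinite order. The exceptional set there depends on the prime, whereas the conjecture fixes the mapping class and lets the prime vary. We know of no earlier result that applies to a generic mapping class of a closed surface.

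The $h$-adic study of $\rho_\zeta$ is due to Gilmer and Masbaum \cite{GM1,GM2}. Division of skeins by $h$, and the use of highest weights for the symplectic group, both come from their work. As we recall it, recent work of Detcherry applies the $h$-adic expansion to the conjecture at prime levels for the commutator subgroup of the Johnson kernel. Our other main tool is Tsuji's formula for the logarithm of a Dehn twist \cite{Ts}.

Section \ref{chars} recalls the structure of the character ring near the trivial character. Section \ref{skein} collects what we need about skein algebras and quantum representations. Section \ref{roots} draws the consequence of finite order at a root of unity of order $2p$. In Section \ref{tsuji} we use Tsuji's theorem to construct $\cG$ and the open condition. Section \ref{order} proves the main theorem, applies it to random walks, and ends with the limits of the method.

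\section{$SL_2$-Characters near the Trivial Character}\label{chars}

This section describes the cotangent space of a character variety at the trivial character.

Let $\pi$ be a finitely generated group. Its {\bf universal $SL_2$-character ring} $\mathcal{X}(\pi)$, taken over $\Qb$, is generated by the functions $\Tr(x)$ for $x\in\pi$. The functions $\Tr(x)-2$ generate the maximal ideal $\fn_\pi$ of the trivial character. Write $H_\pi=H_1(\pi;\Qb)$.

\begin{fact}[\cite{BH,MW}]\label{cotangent}
There is an exact sequence, natural in $\pi$,
\be \textstyle\bigwedge^3H_\pi\longrightarrow \fn_\pi/\fn_\pi^2\longrightarrow \Sym^2H_\pi\longrightarrow 0. \ee
The first map sends $x\wedge y\wedge z$ to $\Tr(xyz)-\Tr(xzy)$. The second sends $\Tr(x)-2$ to $[x]^2$.
\end{fact}

In particular $\fn_\pi/\fn_\pi^2=\Sym^2H_\pi$ when $\pi$ has at most two generators.

\begin{lemma}\label{kernel}
Let $\pi\to\pi'$ be onto. Let $I$ be the kernel of $H_\pi\to H_{\pi'}$ and let $J$ be the kernel of $\fn_\pi/\fn_\pi^2\to\fn_{\pi'}/\fn_{\pi'}^2$. Then $J$ contains the image of $I\wedge H_\pi\wedge H_\pi$ and maps onto $I\cdot H_\pi\subset\Sym^2H_\pi$. Every element of $J$ is represented by an element of $\fn_\pi$ whose image in $\mathcal{X}(\pi')$ is zero.
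\end{lemma}

\proof The first assertion is naturality. The second follows from a diagram chase, because $\bigwedge^3H_\pi\to\bigwedge^3H_{\pi'}$ is onto. The third holds because $\fn_\pi^2\to\fn_{\pi'}^2$ is onto. \qed

\section{Kauffman bracket skein algebra}\label{skein}

In this section we filter the skein algebra by the powers of its augmentation ideal, and list the properties of quantum representations that will be used.

The {\bf Kauffman bracket skein module} $K(Y)$ of an oriented three-manifold $Y$ is the $\bZ[A^{\pm1}]$-module spanned by isotopy classes of framed links in $Y$, subject to
\be L_\times=AL_0+A^{-1}L_\infty,\qquad \bigcirc\sqcup L=\delta L,\qquad \delta=-A^2-A^{-2}. \ee
Here $L_0$ and $L_\infty$ are the two smoothings of a crossing of $L_\times$. Throughout the paper
\be h=A+1. \ee
By \cite{Bu,PS} the ring $(K(Y)/hK(Y))\otimes\Qb$ is $\mathcal{X}(\pi_1(Y))$, with a knot corresponding to minus its trace.

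For a compact oriented surface $F$, stacking makes $K(F)=K(F\times[0,1])$ an algebra. It is a finitely generated ring \cite{Bu2}. As a module it is free on the isotopy classes of disjoint unions of essential simple closed curves \cite{Pr}. The {\bf augmentation} is the ring homomorphism
\be \epsilon:K(F)\to\bZ,\qquad \epsilon(A)=-1,\qquad \epsilon(L)=(-2)^{|L|}, \ee
where $|L|$ is the number of components. Its kernel $\fm$ is generated as an ideal by $h$ and the skeins $\gamma+2$, where $\gamma$ runs over simple closed curves. These elements therefore span $\fm/\fm^2$. Each $\fm/\fm^n$ is a finitely generated abelian group.

\begin{lemma}\label{comm}
For $i,j\geq1$ we have $[\fm^i,\fm^j]\subset h\,\fm^{i+j-1}$.
\end{lemma}

\proof If $x$ and $y$ are links, one passes from $xy$ to $yx$ by changing crossings between distinct components. Each change contributes $\pm(A-A^{-1})(L_0-L_\infty)$. The links $L_0$ and $L_\infty$ have the same number of components, so $L_0-L_\infty\in\fm$. Hence all commutators lie in $h\fm$, and the lemma follows from the Leibniz rule. \qed

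From now on $F$ is closed of genus $g\geq2$, and we fix a Heegaard splitting $S^3=U\cup_FU'$. The algebra $K(F)$ acts on the free module $K(U)$, and $x\mapsto x\emptyset$ maps $K(F)$ onto $K(U)$. Inclusion in $S^3$ gives the Kauffman bracket
\be \langle\ \rangle:K(U)\to\bZ[A^{\pm1}],\qquad \langle\emptyset\rangle=1. \ee
The next lemma is known \cite{CM,GM1}. We include its short proof.

\begin{lemma}\label{divisible}
If $x\in\fm^n$ then $\langle x\emptyset\rangle$ is divisible by $h^n$.
\end{lemma}

\proof To {\bf mark} a component of a link is to replace it by itself plus twice the empty link. The ideal $\fm^n$ is spanned over $\bZ[A^{\pm1}]$ by $h^{n-j}$ times links with $j$ marked components. It is enough to show that a link in $S^3$ with $j$ marked components has bracket divisible by $h^j$. We use induction on $j$. Note that a link with $j$ marked components is a sum of links with $j-1$ marked components.

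A crossing change alters the marked link by $\pm(A-A^{-1})(L_0-L_\infty)$, where the components through the crossing have been unmarked and then smoothed. If at most one of these components was marked, then $L_0$ and $L_\infty$ have at least $j-1$ marked components. Otherwise each smoothing joins two components into one, and marking this component in both links does not change $L_0-L_\infty$. In either case the bracket changes by a multiple of $h\cdot h^{j-1}$. The same holds for a change of framing, since $-A^3\equiv1$ modulo $h$.

Modulo $h^j$ we may therefore replace the link by an unlink with zero framing. Its bracket is divisible by $(\delta+2)^j$, and hence by $h^j$. \qed

\begin{definition}
The {\bf Rees algebra} and the {\bf Rees module} are
\be \cR=\bigcup_{n\geq0}h^{-n}\fm^n\subset K(F)[h^{-1}],\qquad \cM=\cR\,\emptyset\subset K(U)[h^{-1}]. \ee
For a simple closed curve $\gamma$ put $\hat\gamma=(\gamma+2)/h\in\cR$.
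\end{definition}

The ring $\cR$ is generated by $h^{-1}\fm$, it is preserved by $\Mod(F)$, and
\be\label{inside} h^{-1}\fm^{j+1}\subset h^j\cR. \ee
By Lemma \ref{divisible} the bracket extends to a map $\cM\to\bZ[A^{\pm1}]$.

Let $p\geq5$ be a prime and let $\zeta$ be a root of unity of order $2p$. Set $A=\zeta$. The space $V_\zeta$ is the quotient of $K(U)\otimes\bQ(\zeta)$ by the kernel of its pairing with $K(U')$ in $S^3$.

\begin{fact}[\cite{BHMV}]\label{tqft}
The following hold.
\begin{enumerate}
\item The bracket descends to $V_\zeta$, and the action of the skein algebra descends to a homomorphism $T:K(F)\to\End(V_\zeta)$.
\item The {\bf quantum representation} $\rho_\zeta:\Mod(F)\to PGL(V_\zeta)$ satisfies
\be \rho_\zeta(\varphi)\,T(x)\,\rho_\zeta(\varphi)^{-1}=T(\varphi x). \ee
\item Every simple closed curve $\gamma$ satisfies
\be\label{minpoly} \prod_{j=1}^{(p-1)/2}\left(T(\gamma)+\zeta^{2j}+\zeta^{-2j}\right)=0. \ee
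\item The quantum representation at a root of unity of order $4p$ is the tensor product of the one at a root of order $2p$ with a second projective representation.
\end{enumerate}
\end{fact}

\begin{rem}\label{fourp}
A tensor product has finite projective order only if both factors do. By (4) it is enough to prove Theorem \ref{main} for roots of order $2p$. The counterpart of (4) for skein algebras is the isomorphism in \cite{FKL} relating the parameters ${\bf i}\zeta$ and $\zeta$.
\end{rem}

\section{Skein Algebras at Roots of Order $2p$}\label{roots}

The skein algebra at a root of unity $\zeta$ of order $2p$ is compared with the one at $-1$ by reducing modulo powers of $h=1+\zeta$.

Let $\bO$ be the localization of $\bZ[\zeta]$ at the prime $(h)$. Since $1-h=-\zeta$ is a primitive $p$th root of unity, $\bO$ is a discrete valuation ring in which $p$ is a unit times $h^{p-1}$. For $j\leq3$ we have $\bO/h^j\bO=\mathbb{F}_p[h]/(h^j)$.

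The map $T$ extends to $\cR$. Let $\cB\subset\End(V_\zeta)$ be the $\bO$-span of $T(\cR)$. This is a torsion free $\bO$-algebra, on which $\Mod(F)$ acts through conjugation by $\rho_\zeta$. For $j\leq3$ put
\be \cB_j=(\cB/h^j\cB)\otimes_{\mathbb{F}_p}\Fb,\qquad \cN=(\cB\emptyset/h^2\cB\emptyset)\otimes_{\mathbb{F}_p}\Fb. \ee
Then $\cN$ is a $\cB_2$-module. By Lemma \ref{divisible} the bracket induces a map
\be\label{bracketp} \langle\ \rangle:\cN\to\Fb[h]/(h^2). \ee
Multiplication by $h$ gives an injection $\cB_2\to\cB_3$. We write
\be \hbar=\log(-A)=-h-\tfrac12h^2-\cdots, \ee
always truncated at the order under consideration.

The following proposition is in the spirit of Minkowski's lemma on torsion in congruence subgroups. It is the only place where finite order is used.

\begin{prop}\label{finite}
Let $u$ be an $\bO$-linear automorphism of $\cB$ whose order is a power of $p$. Suppose that $Z\in\cB_2$ and that $u$ acts on $\cB_3$ as
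\be\label{uexp} 1+\hbar\ad Z+\tfrac12\hbar^2(\ad Z)^2. \ee
Then $Z^p-Z$ is central in $\cB_2$.
\end{prop}

\proof Since $u$ is the identity modulo $h$, we can write $u=1+hD$ for an $\bO$-linear endomorphism $D$ of $\cB$. Put $d_j=((1-h)^j-1)/h$. Then
\be\label{up} u^p-1=h^p\prod_{j=0}^{p-1}(D-d_j). \ee
In particular $w=u^{p^i}$ lies in $1+h^p\bO[D]$ for every $i\geq1$. It follows that
\be 1+w+\cdots+w^{p-1}\in p+h^p\bO[D]=p\,(1+h\bO[D]). \ee
Choose $n\geq1$ with $u^{p^n}=1$. Factoring $u^{p^n}-1$ gives
\be 0=p^{n-1}(1+hP(D))\,(u^p-1) \ee
for some polynomial $P$ over $\bO$. Substitute (\ref{up}) and cancel $p^{n-1}h^p$, which is allowed because $\cB$ is torsion free. The operator $1+hP(D)$ is invertible on $\cB_2$, so $\prod_j(D-d_j)=0$ on $\cB_2$.

Modulo $h^2$ we have $d_j=-j+\frac h2(j^2-j)$. The differences of the $d_j$ are units, so $\cB_2$ is the direct sum of the kernels of the operators $D-d_j$.

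Let $\partial=\ad Z$. Dividing (\ref{uexp}) by $h$ after subtracting $1$ shows that on $\cB_2$
\be D=-\partial+\tfrac h2(\partial^2-\partial),\qquad\text{and therefore}\qquad \partial=-D+\tfrac h2(D^2+D). \ee
On the kernel of $D-d_j$ the last expression is multiplication by $j$. Hence $\partial^p=\partial$. In characteristic $p$ we have $(\ad Z)^p=\ad(Z^p)$, which gives the result. \qed

We will also need to raise Dehn twists to powers in $\Fb$. This is possible because the polynomial in (\ref{minpoly}) has degree only about $p/2$.

\begin{lemma}\label{conjugate}
Let $\gamma$ be a simple closed curve, and let $\Lambda\in\cB_2$ be $\hat\gamma$ times a polynomial in $h$ and $\hat\gamma$ over $\Fb$. Suppose that $Z\in\cB_2$ satisfies $(\ad\Lambda)^dZ=0$, where $2d<p$. Then $Z$ is conjugate by a unit of $\cB_2$ to
\be \sum_{j<d}\frac1{j!}(\ad\Lambda)^jZ. \ee
\end{lemma}

\proof Put $r=(p-1)/2$. Each $\zeta^{2j}+\zeta^{-2j}-2$ is divisible by $h^2$. Dividing (\ref{minpoly}) by $h^r$ shows that in $\cB_2$ the element $\hat\gamma^{\,r}$ is a scalar multiple of $h\hat\gamma^{\,r-1}$. Thus $\hat\gamma^{\,r+1}=0$, and so $\Lambda^{r+1}=0$. The element $W=\sum_{n<p}\Lambda^n/n!$ is a unit, and
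\be WZ=\sum_{j<d}\ \sum_{i<p-j}\frac{(\ad\Lambda)^jZ}{j!}\,\frac{\Lambda^i}{i!}. \ee
For $j<d$ we have $p-j\geq r+1$, so each sum over $i$ equals $W$. \qed

\section{Applying a theorem of Tsuji}\label{tsuji}

This section constructs the group $\cG$ and the open condition. No prime appears in it. Throughout the section the modules $K(F)$, $\fm$, $\cR$ and $\cM$ are tensored with $\Qb$, and $H=H_1(F;\Qb)$.

By Lemma \ref{comm} the commutator makes
\be \fL=h^{-1}\fm/h^{-1}\fm^4,\qquad \fL^+=h^{-1}\fm^2/h^{-1}\fm^4,\qquad \fl=\fL/\fL^+ \ee
into finite dimensional Lie algebras. If $X\in\fL^+$ then $(\ad X)^3=0$ on $\fL$. By (\ref{inside}) there are maps
\be\label{maps} \fL\to\cR/h^3\cR,\qquad \fl\to\cR/h\cR,\qquad \fL^+\to\cR/h^2\cR, \ee
the last one being $X\mapsto X/\hbar$. The images of the first two generate their targets as algebras.

For a simple closed curve $\gamma$ define
\be \Lambda_\gamma=\frac1{4\hbar}\left(\operatorname{arccosh}\left(-\frac\gamma2\right)\right)^2=\frac1{4\hbar}\Big(-(\gamma+2)+\cdots\Big), \ee
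where the square is expanded as a power series in $\gamma+2$. As an element of $\fL$ it is represented by $\hat\gamma$ times a polynomial in $h$ and $\hat\gamma$ with rational coefficients.

\begin{theorem}[\cite{Ts}]\label{log}
The Dehn twist $t_\gamma$, with a suitable convention for its direction, acts unipotently on each quotient $K(F)/\fm^n$, and its logarithm is $\ad\Lambda_\gamma$.
\end{theorem}

Multiplication by $h$ identifies $\fl/\Qb1$ with $\fn_{\pi_1(F)}/\fn_{\pi_1(F)}^2$. Call the image of an element of $\fl$ in $\Sym^2H$ its {\bf symbol}. The space $\fl$ is spanned by $1$ and the $\Lambda_\gamma$. The symbol of $\Lambda_\gamma$ is a fixed nonzero multiple of $[\gamma]^2$. We identify $\Sym^2H$ with $\mathfrak{sp}(H)$ so that this symbol becomes the logarithm of $t_\gamma$ acting on $H$. By Theorem \ref{log} the symbol is then a surjective homomorphism of Lie algebras $\fl\to\mathfrak{sp}(H)$.

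\begin{definition}
The group $\cG$ is the Zariski closure of the image of $\Mod(F)$ in $Sp(H)\times GL(\fL)$. The Lie algebra $\fg\subset\fL$ is generated by $1$ and all the $\Lambda_\gamma$.
\end{definition}

We use standard facts about algebraic groups from \cite[\S\S2, 7, 11, 12]{Bo}. Dehn twists generate $\Mod(F)$, so $\cG$ is generated by the one parameter groups $t_\gamma^s$, which act on $\fL$ as $\exp(s\ad\Lambda_\gamma)$. Hence $\cG$ is connected, each of its elements is a finite product
\be\label{product} t_{\gamma_1}^{s_1}\cdots t_{\gamma_r}^{s_r},\qquad s_i\in\Qb, \ee
and its Lie algebra is identified with $\ad\fg$. The algebra $\fg$ is $\cG$-invariant and maps onto $\fl$.

The projection $\cG\to Sp(H)$ is onto. By Fact \ref{cotangent} its kernel acts unipotently on $\fm/\fm^2$, and so on each $\fm^j/\fm^{j+1}$ with $j\leq 3$. The kernel is therefore unipotent.

Choose disjoint one-holed tori $F_1,\dots,F_g$ in $F$ which are standard for the Heegaard splitting. Thus $F_i$ contains curves $a_i$ and $b_i$ that meet once, the curves $a_i$ and $\partial F_i$ bound disks in $U$, and $b_i$ bounds a disk in $U'$. The closure in $\cG$ of the group generated by $t_{a_i}$ and $t_{b_i}$ maps onto $SL(H_1(F_i;\Qb))$. Choose in it a torus $\cT_i$ that maps isomorphically onto the diagonal torus for the basis $a_i,b_i$. These tori commute, and $\cT=\cT_1\cdots\cT_g$ is a maximal torus of $\cG$. Let $\lambda_i$ be the weight of $[b_i]$.

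There is an element $E_i$ of the Lie algebra generated by $\Lambda_{a_i}$ and $\Lambda_{b_i}$ such that $\ad E_i$ multiplies vectors of weight $\sum n_j\lambda_j$ in $\fL$ by $n_i$. The $E_i$ commute, and the symbol of $E_i$ is a multiple of $[a_i][b_i]$.

Every weight of $\bigwedge^3H$ has odd coordinate sum. Fact \ref{cotangent} therefore shows that the weight space $\fl_0$ is spanned by $1,E_1,\dots,E_g$. It also shows that for each root $w$ of $\mathfrak{sp}(H)$ the symbol maps $\fl_w$ isomorphically onto the root space. Let $\fg_0^+$ be the space of elements of weight zero in $\fg\cap\fL^+$. The centralizer of $\cT$ in $\cG$ is connected, and its Lie algebra is spanned by the $\ad E_i$ and $\ad\fg_0^+$. So this centralizer is
\be\label{cartan} \cT\times\exp(\ad\fg_0^+). \ee

We now decompose $\ov\cM=\cM/h\cM$ under the $E_i$. The bracket induces a map $\ov\cM\to\Qb$ that is nonzero on $\emptyset$.

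\begin{lemma}\label{weights}
After adding constants to the $E_i$, the module $\ov\cM$ is the direct sum of their joint eigenspaces $\ov\cM_w$, where $w=\sum n_i\lambda_i$ with integers $n_i\geq0$. Moreover
\be \ov\cM_0=\Qb\,\emptyset,\qquad \ov\cM_{\lambda_i+\lambda_j}=\fl_{\lambda_i+\lambda_j}\emptyset. \ee
The space $\ov\cM_{2\lambda_1}$ is one dimensional, and $v\mapsto\langle\hat a_1v\rangle$ is nonzero on it.
\end{lemma}

\proof Let $\mathfrak{p}\subset\fl$ be the subalgebra of elements that preserve the line $\Qb\emptyset\subset\ov\cM$. Apply Lemma \ref{kernel} to $\pi_1(F)\to\pi_1(U)$. Here $I$ is spanned by the $[a_i]$.

We claim that $\mathfrak{p}$ contains the preimage of $J$ in $\fl$. An element of this preimage can be written as $x/h$ with $x\emptyset\in hK(U)$. Thus $(x/h)\emptyset=y\emptyset$ for some $y\in K(F)$. Since $y\in\epsilon(y)+h\cR$, the claim follows.

The element $E_i$ comes from the skein algebra of $F_i$, whose fundamental group has two generators. The map $\pi_1(F_i)\to\pi_1(U)$ factors through the cyclic group generated by $b_i$, where the symbol $[a_i][b_i]$ becomes zero. By Fact \ref{cotangent} the class of $E_i$ lies in $J$. So $E_i\in\mathfrak{p}$, and after adding a constant we have $E_i\emptyset=0$ in $\ov\cM$.

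It follows that $\mathfrak{p}$ is a sum of weight spaces. By Lemma \ref{kernel} the weights of $\fl/\mathfrak{p}$ are among those of $\Sym^2(H/I)$ and $\bigwedge^3(H/I)$. They have the form $\lambda_i+\lambda_j$ or $\lambda_i+\lambda_j+\lambda_k$. Choose weight vectors spanning a complement of $\mathfrak{p}$. The image of $\fl$ generates $\cR/h\cR$, so by the Poincar\'{e}--Birkhoff--Witt theorem $\ov\cM$ is spanned by monomials in these vectors applied to $\emptyset$. This proves everything except the last sentence.

The elements of $\fl$ that come from $F_1$ form a $\cT$-invariant subspace, and each of them is determined up to a constant by its symbol. Hence $\hat b_1=x+\kappa$, where $x$ spans $\fl_{2\lambda_1}$ and $\kappa$ is a constant. The skein $a_1b_1\emptyset$ is a Hopf link, so
\be \langle(a_1+2)(b_1+2)\emptyset\rangle=(A^4+A^{-4})(A^2+A^{-2})+4\delta+4\equiv24h^2\pmod{h^3}. \ee
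Also $\langle(a_1+2)\emptyset\rangle=\delta+2$ is divisible by $h^2$. Therefore $\langle\hat a_1x\emptyset\rangle=24$. \qed

Since $\cM$ has no $h$-torsion, $\cM/h^2\cM$ is free over $\Qb[h]/(h^2)$. It is the direct sum of the generalized joint eigenspaces of the $E_i$, and these reduce modulo $h$ to the spaces $\ov\cM_w$. The summands of weights $0$ and $2\lambda_1$ are thus free of rank one. Choose generators $v_0$ and $v_1$ for them, with $v_0\equiv\emptyset$ modulo $h$.

If $X\in\fg_0^+$ then $[E_i,X]=0$ in $\fL$. So $X/\hbar$ commutes with the $E_i$ on $\cM/h^2\cM$, and
\be\label{eigen} (X/\hbar)\,v_0=\beta_0v_0,\qquad (X/\hbar)\,v_1=\beta_1v_1 \ee
for some $\beta_0,\beta_1\in\Qb[h]/(h^2)$.

\begin{definition}\label{nu}
For $X\in\fg_0^+$ let $\nu(X)\in\Qb$ be the coefficient of $h$ in $\beta_1-\beta_0$. An element of $\cG$ is {\bf admissible} if it is conjugate in $\cG$ to $\tau\exp(\ad X)$, where $\tau\in\cT$, $X\in\fg_0^+$ and $\nu(X)\neq0$.
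\end{definition}

The next proposition is where the hypothesis $g\geq2$ is needed.

\begin{prop}\label{nonzero}
The linear function $\nu$ is not zero on $\fg_0^+$.
\end{prop}

\proof Let $c=\partial F_1$. Its homology class in $F_1$ is zero, so by Fact \ref{cotangent} the skein $c+2$ is congruent to a constant times $h$ modulo $\fm^2$. The constant is zero by Lemma \ref{divisible}, since $\langle(c+2)\emptyset\rangle=\delta+2$ is divisible by $h^2$. Thus $c+2\in\fm^2$. As $c$ is disjoint from all the $a_i$ and $b_i$, we get $\Lambda_c\in\fg_0^+$. Put
\be Y=\Lambda_c/\hbar=-(c+2)/(4\hbar^2). \ee
If $c$ acts on an element of $\cM$ by $-A^{2n}-A^{-2n}$, then $Y$ acts on its image in $\ov\cM$ by $n^2$. Since $Y$ commutes with the $E_i$, it acts by $n^2$ on every weight component of that image.

The curve $c$ bounds a disk in $U$ that misses $b_1$, so it acts on $\hat b_1\emptyset$ by $-A^2-A^{-2}$. Hence
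\be\label{one} Y=1\quad\text{on }\ov\cM_{2\lambda_1}. \ee
Let $b$ be a band sum of $b_1$ and $b_2$ along an arc in $F$ that crosses $c$ once. The skein $(\delta b-b_1b_2)\emptyset$ meets the disk bounded by $c$ in $\delta$ times the Jones--Wenzl idempotent on two strands. So $c$ acts on it by $-A^6-A^{-6}$. Modulo $\fm^2$,
\be \delta b-b_1b_2\equiv2(b_1+2)+2(b_2+2)-2(b+2). \ee
The symbol of $(\delta b-b_1b_2)/h$ is therefore a nonzero multiple of $[b_1][b_2]$, and its component of weight $\lambda_1+\lambda_2$ spans $\fl_{\lambda_1+\lambda_2}$. By Lemma \ref{weights},
\be\label{nine} Y=9\quad\text{on }\ov\cM_{\lambda_1+\lambda_2}. \ee

Choose $e,f\in\fg$ of weights $\lambda_1-\lambda_2$ and $\lambda_2-\lambda_1$ with nonzero symbols, and set
\be X=\big[\,[e,\Lambda_c],[f,\Lambda_c]\,\big]\in\fg_0^+. \ee
Then $X/\hbar=\hbar\,C$, where $C=[[e,Y],[f,Y]]$. To find $\nu(X)$ it is enough to know $C$ on $\ov\cM$.

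By Lemma \ref{weights}, operators of weight $\pm(\lambda_1-\lambda_2)$ kill $\emptyset$. Hence $C\emptyset=0$ and $\beta_0=0$. Let $x$ span $\fl_{2\lambda_1}$ and put $v=x\emptyset$. The vector $[e,Y]v$ has weight $3\lambda_1-\lambda_2$, so it is zero. By (\ref{one}) and (\ref{nine}),
\be [f,Y]v=-8fv,\qquad [e,Y]fv=8\,efv,\qquad Cv=-64\,efv. \ee
Finally $efv=[e,[f,x]]\emptyset$. In $\mathfrak{sp}(H)$, and so in $\fl$, the element $[e,[f,x]]$ is a nonzero multiple of $x$. Therefore $\beta_1$ is a nonzero multiple of $h$, and $\nu(X)\neq0$. \qed

\begin{cor}\label{open}
The admissible elements contain a nonempty Zariski open subset $\cU$ of $\cG$.
\end{cor}

\proof The conjugates of the Cartan subgroup (\ref{cartan}) are dense in $\cG$ \cite[12.1]{Bo}. Thus
\be \cG\times\cT\times\fg_0^+\to\cG,\qquad (\psi,\tau,X)\mapsto\psi\,\tau\exp(\ad X)\,\psi^{-1} \ee
is a dominant morphism of irreducible varieties. By Proposition \ref{nonzero} the set where $\nu(X)\neq0$ is open and dense in the domain. Its image is dense and constructible, so it contains a nonempty open set. \qed

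\section{The order of $\rho_\zeta(\varphi)$}\label{order}

In this section we reduce the constructions of Section \ref{tsuji} modulo a large prime and compare them with Proposition \ref{finite}.

\begin{theorem}\label{main}
Let $F$ be a closed oriented surface of genus at least two. There is a nonempty Zariski open subset $\cU$ of $\cG$ with the following property. If the image of $\varphi\in\Mod(F)$ lies in $\cU$, then for all but finitely many primes $p$, and every root of unity $\zeta$ of order $2p$ or $4p$, the element $\rho_\zeta(\varphi)$ has infinite order.
\end{theorem}

\proof By Corollary \ref{open} it is enough to treat a mapping class $\varphi$ whose image is admissible. By Remark \ref{fourp} we may assume that $\zeta$ has order $2p$. Write the image of $\varphi$ as $\psi\tau\exp(\ad X)\psi^{-1}$ with $\nu(X)\neq0$, and write $\psi$ in the form (\ref{product}). On $\fL$ we then have
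\be\label{jordan} \varphi=\sigma\exp(\ad X'),\qquad X'=\psi(X)\in\fL^+, \ee
where $\sigma=\psi\tau\psi^{-1}$ is diagonalizable and commutes with $\ad X'$.

Since $v_0\equiv\emptyset$ modulo $h$, the vector $v_0$ generates the $\cR$-module $\cM/h^2\cM$. Choose $y\in\cR\otimes\Qb$ with
\be\label{yv} v_1=y\,v_0. \ee

We have now made finitely many choices, subject to finitely many identities. Let $R\subset\Qb$ be obtained from the ring of integers of a number field by inverting a multiple $N$ of $6$. Let $\fL_R$ be defined like $\fL$, with $R$ in place of $\Qb$. Take the field and $N$ large enough that the following hold.
\begin{enumerate}
\item The module $\fL_R$ is free. It has a basis of eigenvectors of $\sigma$, whose eigenvalues are units of $R$.
\item The numbers $s_i$ in (\ref{product}) and the coefficients of the polynomials representing the $\Lambda_{\gamma_i}$ lie in $R$. Every prime that is at most $2\dim\fL$ divides $N$.
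\item The elements $X$, $X'$, $v_0$, $v_1$, $y$, $\beta_0$, $\beta_1$ are defined over $R$, and the identities (\ref{eigen}) and (\ref{yv}) hold over $R$.
\item The number $\nu(X)$ and the constant term of $\langle\hat a_1v_1\rangle$ are units of $R$.
\end{enumerate}
The constant term in (4) is nonzero by Lemma \ref{weights}.

Let $p$ be a prime that does not divide $N$, and choose a ring homomorphism $R\to\Fb$. Together with $T$, it gives ring homomorphisms $\cR\otimes R\to\cB_j$. It also gives a map of modules $\cM\otimes R\to\cN$ that respects the bracket. We use the same letters for elements and their images.

Suppose that $\rho_\zeta(\varphi)$ has finite order. By Fact \ref{tqft}, $\varphi$ then has finite order on $\cB$. By (1), the order of $\sigma$ on $\fL_R\otimes_R\Fb$ is finite and prime to $p$. So there is a positive integer $m$, prime to $p$, such that $\sigma^m=1$ on $\fL_R\otimes_R\Fb$ and such that the order of $u=\varphi^m$ on $\cB$ is a power of $p$.

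By (\ref{jordan}), $u$ acts on $\fL_R\otimes_R\Fb$ as $\exp(m\ad X')$. Put $Z'=X'/\hbar\in\cB_2$. Both $u$ and
\be 1+\hbar\ad(mZ')+\tfrac12\hbar^2\big(\ad(mZ')\big)^2 \ee
are algebra automorphisms of $\cB_3$. They agree on the image of $\fL_R$, which generates $\cB_3$, so they are equal. Proposition \ref{finite} shows that $(mZ')^p-mZ'=m(Z'^p-Z')$ is central in $\cB_2$. Hence $Z'^p-Z'$ is central.

Put $Z=X/\hbar\in\cB_2$. The element $X'$ is obtained from $X$ by applying the operators $\exp(s_i\ad\Lambda_{\gamma_i})$ in turn. By (2), Lemma \ref{conjugate} applies at each step, with $\Lambda=s_i\Lambda_{\gamma_i}$ and $d=\dim\fL$. So $Z$ and $Z'$ are conjugate in $\cB_2$, and $Z^p-Z$ is central as well.

In particular $Z^p-Z$ commutes with $y$. Using (\ref{eigen}) and (\ref{yv}) we compute in $\cN$ that
\be (\beta_1^p-\beta_1)v_1=(Z^p-Z)\,y\,v_0=y\,(Z^p-Z)\,v_0=(\beta_0^p-\beta_0)v_1. \ee
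Apply $\hat a_1$ and then the bracket (\ref{bracketp}). By (4), $\langle\hat a_1v_1\rangle$ is a unit of $\Fb[h]/(h^2)$. Cancelling it gives
\be (\beta_1-\beta_0)^p=\beta_1-\beta_0\quad\text{in }\Fb[h]/(h^2). \ee
A $p$th power in this ring has no term linear in $h$. The coefficient of $h$ on the right is the image of $\nu(X)$, which is nonzero by (4). This contradiction shows that $\rho_\zeta(\varphi)$ has infinite order whenever $p$ does not divide $N$. \qed

\subsection{Random mapping classes}

In this subsection we show that the condition in Theorem \ref{main} holds for almost all mapping classes.

\begin{cor}\label{random}
Fix a finite symmetric generating set of $\Mod(F)$. Let $\varphi_n$ be a product of $n$ generators chosen independently and uniformly at random. With probability tending to $1$ as $n\to\infty$, the element $\rho_\zeta(\varphi_n)$ has infinite order for all but finitely many primes $p$ and all $\zeta$ of order $2p$ or $4p$.
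\end{cor}

\proof The group $\Mod(F)$ preserves a lattice in $H\oplus\fL$, so it maps to $GL_r(\bZ)$ for some $r$, and $\cG$ is defined over $\bQ$. Choose a nonzero regular function on $\cG$ that vanishes outside $\cU$. Let $f$ be the product of its Galois conjugates. Then $f$ is defined over $\bQ$, and it is nonzero because $\cG$ is irreducible. We must show that the probability of $f(\varphi_n)=0$ tends to zero.

Let $\Gamma$ be the closure of the image of $\Mod(F)$ in $GL_r$ of the $2$-adic integers. It is a compact $2$-adic Lie group, and $f$ is analytic on it. Every nonempty open subset of $\Gamma$ contains the image of a coset of a finite index subgroup of $\Mod(F)$. That image is Zariski dense, since $\cG$ is connected. So $f$ does not vanish identically on any nonempty open set, and its zero set is a closed set of Haar measure zero.

Given $\eta>0$, there is therefore a finite quotient $Q$ of $\Gamma$ in which the image of the zero set has at most $\eta|Q|$ elements. The induced random walk on $Q$ is irreducible and symmetric, so its period is at most two. The upper limit of the probability that it is at any given element is at most $2/|Q|$. Hence the upper limit of the probability of $f(\varphi_n)=0$ is at most $2\eta$. \qed

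\subsection{Limits of the method}

The admissibility condition cannot be dropped. For the separating curve $c$ of Proposition \ref{nonzero}, the twist $t_c=\exp(\ad\Lambda_c)$ lies in the Cartan subgroup (\ref{cartan}), yet it has finite order in every $\rho_\zeta$. In this case $c$ acts on both $v_0$ and $v_1$ by $\delta$, so $\nu(\Lambda_c)=0$.

The proof needs the unipotent part of $\varphi$ to centralize a maximal torus of $\cG$, since that is how the eigenvectors $v_0$ and $v_1$ are found. This holds for generic mapping classes, but there is no reason for it to hold for a given element of the Torelli group. The proof also needs the level to be prime. When $-\zeta$ has order $p^2$, for example, the numbers $d_j$ in Proposition \ref{finite} are no longer distinct modulo $h$. Neither difficulty is evidence against the conjecture of \cite{AMU} in the remaining cases.

\end{document}
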